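\documentclass{amsart}
\usepackage{amssymb}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Cp}{\mathbb{C}_p}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\UU}{\mathbb{U}}
\newcommand{\Kbar}{\overline{K}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\bB}{\mathbf{B}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\bR}{\mathbf{R}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\su}{\mathsf{u}}
\newcommand{\oa}[1]{{#1}^{\rm oa}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\trdeg}{trdeg}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\End}{End}

\begin{document}
\title{$p$-adic proximity and unlikely intersections}
\author{Claude}
\date{Autonomous unpublished manuscript}

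\begin{abstract}
We prove a metric form, in the spirit of the Tate-Voloch Conjecture, of the theorem of Habegger and Pila on unlikely intersections in abelian varieties. A point on a curve that lies in no proper coset can be $p$-adically close to a subgroup of codimension $2$ only if it is close to a point defined over one fixed local field. This holds for every prime and every type of reduction, uniformly over all algebraic subgroups and all rational analytic cosets. It extends to subvarieties of any dimension away from the anomalous locus. Over a number field, finiteness persists when the excess relation is replaced by a congruence.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

The Zilber-Pink Conjecture says that a subvariety $V$ of an abelian variety $X$ seldom meets an algebraic subgroup of codimension greater than $\dim V$. Our aim is to show that, in the $p$-adic metric, $V$ seldom even comes close to one. Subvarieties are closed and geometrically irreducible, and a coset is a translate of an abelian subvariety.

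We begin with curves. Let $p$ be a prime, $K\subset\Cp$ a finite extension of $\QQ_p$, and $X$ an abelian variety over $K$. Nothing is assumed about its reduction. A projective embedding gives a metric $\dist\le 1$ on $X(\Cp)$. We put
\[
X^{[r]}=\bigcup_{{\rm codim}\,H\ge r}H(\Cp),
\]
the union being over algebraic subgroups $H$ of $X$.

\begin{theorem}\label{thm:curve}
Let $V\subset X$ be a curve defined over $K$ that lies in no proper coset. There are a finite extension $L/K$ and constants $c>0$ and $N\ge1$ such that
\[
\dist(P,X^{[2]})\ge c\,\dist(P,X(L))^N\qquad\text{for all }P\in V(\Cp).
\]
\end{theorem}

The group $X(L)$ is compact. So for every $\eta>0$ the points of $V$ within $c\eta^N$ of some subgroup of codimension at least $2$ lie in finitely many balls of radius $\eta$. In this sense the finiteness of $V\cap X^{[2]}$ survives reduction modulo a high power of $p$, although over the residue field every point is torsion.

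The shape of the statement is forced. If $E$ is an elliptic curve over $\QQ_p$, every $x\in E^3(\QQ_p)$ is a limit of points on one-dimensional subgroups, since $\mathbb{P}^2(\QQ)$ is dense in $\mathbb{P}^2(\QQ_p)$. So $X(L)$ cannot be replaced by a finite set. Moreover, the left-hand side vanishes on all of $E\times\{x\}\subset E^4$, so it is not enough to keep $V$ out of proper algebraic subgroups.

Let us review what was known. Habegger and Pila \cite[Theorem 1.1]{HP} proved that $V\cap X^{[2]}$ is finite for a curve over a number field that lies in no proper algebraic subgroup. Barroero and Dill \cite{BD} extended this to complex curves and reduced the conjecture for abelian varieties to the case of $\overline{\QQ}$. A recent preprint of OpenAI \cite{OAI} proves that case in all dimensions. These results concern exact intersections.

On the $p$-adic side, Tate and Voloch \cite{TV} conjectured that torsion points off $V$ keep a positive distance from $V$. Scanlon \cite{Scanlon} proved this for semi-abelian varieties over $\overline{\QQ}_p$. Corpet \cite{Corpet} observed that the naive extension to finitely generated groups is false and that a Zilber-Pink analogue would need a more refined statement. The work closest to ours is that of Dogra and Pandit \cite{DP}, which builds on Raynaud \cite{Raynaud}, Coleman \cite{Coleman} and Buium \cite{Buium}. For a curve with good reduction over an unramified base, and $p$ greater than twice the genus, they bound explicitly the number of residue discs that meet $X^{[2]}$. They treat unramified points modulo $p^2$, and they obtain a new proof of the Habegger-Pila theorem. Dogra and Saha \cite{DS} study unramified points in higher dimension.

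\medskip

Our method applies in any dimension and to an uncountable family of subgroups. Put $g=\dim X$, identify the tangent space $T_0(X)$ with $K^g$, and let $\log:X(\Cp)\to\Cp^g$ be the logarithm. An \emph{analytic coset} over $K$ of codimension $r$ is a set
\[
\{P\in X(\Cp);\ \ell\log P=b\},
\]
where $\ell:K^g\to K^r$ is linear and surjective and $b\in K^r$. Let $X_K^{[r]}$ be the union of these sets. It contains $X^{[r]}+X(K)$ and all its division points.

A subvariety $Z\subset V$ is \emph{anomalous} if it lies in a translate of an abelian subvariety $Y$ with $\dim Z\ge\max\{1,\dim Y+\dim V-g+1\}$. The complement $\oa V$ of all anomalous subvarieties is Zariski open in $V$; see \cite{RemIII} or \cite[Section 6.1]{HP}.

\begin{theorem}\label{thm:higher}
Let $V\subset X$ be a subvariety defined over $K$, and let $\Omega$ be a finite union of affinoid subdomains of $\oa V$. There are a finite extension $L/K$ and constants $c>0$ and $N\ge 1$ such that
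\[
\dist\big(P,X_K^{[1+\dim V]}\big)\ge c\,\dist(P,X(L))^N\qquad\text{for all }P\in\Omega(\Cp).
\]
\end{theorem}

If $\oa V=V$ we may take $\Omega=V$. This gives Theorem \ref{thm:curve}, and it covers every proper subvariety of a simple abelian variety. In general $\Omega$ cannot be replaced by $\oa V$: if $V$ contains a curve lying in a subgroup of codimension greater than $\dim V$, the inequality fails near that curve. Theorem \ref{thm:general} is a refinement which also applies when $\oa V$ is empty.

Over a number field we recover true finiteness.

\begin{theorem}\label{thm:global}
Let $V\subset X$ be defined over a number field $k$, let $K$ be the completion of $k$ at a finite place, and let $\vartheta>0$. There is $\epsilon>0$ such that only finitely many $P\in\oa V(\overline k)\cap X^{[\dim V]}$ satisfy
\[
\dist\big(\sigma(P),X_K^{[1+\dim V]}\big)\le\epsilon
\]
for a proportion at least $\vartheta$ of the $k$-embeddings $\sigma:k(P)\to\Cp$.
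\end{theorem}

This contains the finiteness of $\oa V\cap X^{[1+\dim V]}$ proved in \cite{HP}. Now the excess relation need only hold to a fixed precision. It may have $p$-adic coefficients and may vary with $\sigma$. In Section \ref{sec:nf} we also deduce the full statement of \cite[Theorem 1.1]{HP} from Theorem \ref{thm:higher} and R\'emond's height bound.

For a single analytic coset we need no hypothesis on $V$ or on the codimension.

\begin{theorem}\label{thm:single}
Let $V\subset X$ be a subvariety and $H$ an analytic coset, both over $K$. For every $\eta>0$ there is $\epsilon>0$ such that any point of $X(\Cp)$ within $\epsilon$ of both $V$ and $H$ is within $\eta$ of $V\cap H$.
\end{theorem}

For $H=\ker\log$ this is Scanlon's theorem for $V$.

Our results stop short of a full metric form of the conjecture. One would like the inequality of Theorem \ref{thm:higher} on all of $V$, with $X(L)$ replaced by a finite union of sets $X(L)+Y$, where the $Y$ are proper abelian subvarieties. We do not prove this, and our constants are ineffective.

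\medskip

The points in Theorem \ref{thm:higher} need not be algebraic, so we use neither heights nor point counting in its proof. Like Scanlon, we pass to an ultraproduct of counterexamples. We lift the points to Fontaine's rings, as in the construction of $p$-adic periods \cite{Colmez}; tilting was applied to problems of Tate-Voloch type by Xie \cite{Xie} and Qiu \cite{Qiu}. The logarithms of the lifts satisfy a Frobenius equation. If they are unbounded, rescaling produces an algebraic curve in the logarithm of $V$, and Ax's Theorem gives a contradiction, as in the strategy of Pila and Zannier \cite{PZ}. If they are bounded, we deform the limit by field embeddings. The weights of Frobenius then provide a derivation, in the spirit of Bogomolov's homotheties \cite{Bog}, and Ax's Theorem applies again.

We may always enlarge $K$ in the local theorems. So, except in Section \ref{sec:nf}, we assume that all endomorphisms of $X$, and hence all abelian subvarieties of its powers, are defined over $K$. If $Y$ is an abelian subvariety we write $\ell(Y)$ for $\ell(T_0(Y))$.

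\section{Functional transcendence}

Let $\UU\supset K$ be a field with a $K$-derivation $D$. For $Q\in X(\UU)$ we obtain the logarithmic derivative $\partial Q\in\UU^g$ by evaluating the invariant differentials on the tangent vector $DQ$. The map $\partial$ is a homomorphism, and its kernel is the group of constant points.

\begin{theorem}[Ax]\label{thm:ax}
Let $D_1,\dots,D_k$ be $K$-derivations of $\UU$ whose common field of constants $\cC$ is algebraically closed. Let $Q\in X(\UU)$ and let $Y$ be the smallest abelian subvariety with $Q\in Y(\UU)+X(\cC)$. If $y\in T_0(Y)\otimes\UU$ satisfies $D_iy=\partial_iQ$ for all $i$, then
\[
\trdeg_\cC\cC(y,Q)\ge\dim Y+{\rm rank}(D_1y,\dots,D_ky).
\]
\end{theorem}
\begin{proof}
See \cite{Ax72} and, for this formulation, \cite[Theorem 3.8]{Kirby}.
\end{proof}

In the next two lemmas there is a single derivation $D$, with algebraically closed field of constants $\cC$, and $\ell:K^g\to K^r$ is any linear map.

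\begin{lemma}\label{lem:ax}
Let $Q$ and $Y$ be as above. Suppose $\ell(\partial Q)=D\delta$ with $\delta\in\UU^r$ and $\trdeg_\cC\cC(\delta)\le1$. Then $\dim\ell(Y)\le\trdeg_\cC\cC(Q)$.
\end{lemma}
\begin{proof}
We may assume $Y\ne0$. Primitives can be adjoined to $\UU$ without new constants, so we may assume $\partial Q=Dy$ with $y\in T_0(Y)\otimes\UU$. Then $\ell(y)-\delta$ is constant. Hence $\trdeg_\cC\cC(y)\le1+\dim Y-\dim\ell(Y)$, and Theorem \ref{thm:ax} gives the claim.
\end{proof}

\begin{definition}
For a subvariety $V$ and an abelian subvariety $Y$, let $e_V(Y)$ be the generic fibre dimension of the map from $V$ to its image in $X/Y$. We call $V$ non-degenerate for $\ell$ if $e_V(Y)<\dim\ell(Y)$ whenever $e_V(Y)>0$.
\end{definition}

\begin{lemma}\label{lem:nondeg}
Let $V$ be defined over $K$ and non-degenerate for $\ell$. Suppose that each of $Q_0,\dots,Q_J\in V(\UU)$ is a generic point of $V$ over $K$.
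\begin{enumerate}
\item[(i)] If $\ell(\partial Q_0)=D\delta$ and $\trdeg_\cC\cC(\delta)\le1$, then $\partial Q_0=0$.
\item[(ii)] Suppose $\ell(\partial Q_j-\partial Q_0)=D\delta_j$ for $1\le j\le J$, where $\cC(\delta_1,\dots,\delta_J)$ has transcendence degree at most $1$ over $\cC$. Suppose that for each $j$ some coordinate of $D\delta_j$ is outside the $K$-span of the coordinates of $D\delta_1,\dots,D\delta_{j-1}$. Then $J\le\dim V$.
\end{enumerate}
\end{lemma}
\begin{proof}
A generic point of $V$ has transcendence degree at most $e_V(Y)$ over any extension of $K$ over which its image in $X/Y$ is algebraic. So (i) follows from Lemma \ref{lem:ax}.

For (ii) let $Y_j\subset X^j$ be the smallest abelian subvariety with a constant translate containing $(Q_1-Q_0,\dots,Q_j-Q_0)$. Let $\lambda_j$ be the dimension of the image of $T_0(Y_j)$ under $\ell\times\dots\times\ell$, and put $\lambda_0=0$. The projection $Y_j\to Y_{j-1}$ is surjective. Let $N_j\subset X$ be the identity component of its kernel. Then $\lambda_j-\lambda_{j-1}\ge\dim\ell(N_j)$. Also $\lambda_j>\lambda_{j-1}$, since otherwise $D\delta_j$ would be a $K$-linear function of $D\delta_1,\dots,D\delta_{j-1}$.

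Let $t_j$ be the transcendence degree of $Q_j$ over $\cC(Q_0,\dots,Q_{j-1})$. The image of $Q_j$ in $X/N_j$ is algebraic over this field, so $t_j\le e_V(N_j)$. Thus $t_j=0$ or $t_j<\dim\ell(N_j)$. In either case $\lambda_j-\lambda_{j-1}\ge t_j+1$. Summing gives
\[
\lambda_J\ge J+\trdeg_\cC\cC(Q_0,\dots,Q_J)-\dim V.
\]
But $\lambda_J\le\trdeg_\cC\cC(Q_0,\dots,Q_J)$ by Lemma \ref{lem:ax} applied in $X^J$.
\end{proof}

We will have to extend a derivation without losing continuity. Results of this kind are familiar in valued differential algebra, cf.\ \cite[Chapter 6]{ADH}.

\begin{lemma}\label{lem:extend}
Let $\UU$ be algebraically closed and spherically complete for a real valuation $\nu$ of residue characteristic $0$. A derivation $D$ from a subfield to $\UU$ that satisfies $\nu(Dy)\ge\nu(y)$ for all $y$ extends to a derivation of $\UU$ with the same property.
\end{lemma}
\begin{proof}
Take a maximal extension, with domain $\mathbb F$. By continuity $\mathbb F$ is complete. Suppose $z$ is a root of a monic integral polynomial $f$ with irreducible reduction and $\deg f>1$. Then $Dz=-f^D(z)/f'(z)$ is integral. Or suppose $z^n=a\in\mathbb F$, where $\nu(z)$ has order $n$ modulo $\nu(\mathbb F^\times)$. Then $Dz/z=Da/(na)$ is integral. In both cases the powers of $z$ give an orthogonal basis of $\mathbb F(z)$, so the inequality persists there. Hence $\mathbb F$ has algebraically closed residue field and divisible value group. As the residue characteristic is $0$, it is algebraically closed.

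Now let $z\in\UU\smallsetminus\mathbb F$. The balls $\{y;\ \nu(y-Da)\ge\nu(z-a)\}$, $a\in\mathbb F$, meet pairwise. Define $Dz$ to be a common point. Then every $z-a$, and so every non-zero element of $\mathbb F(z)$, has integral logarithmic derivative. This contradicts maximality.
\end{proof}

\section{Period rings}

Let $\pi$ be a uniformiser of $K$ and $\mathbb F_q$ its residue field. We normalise the valuation by $v(\pi)=1$. The valuation of a tuple is the minimum over its entries. Let $C\supset\Cp$ be any algebraically closed field that is complete for a real valuation extending $v$. The rings below are functorial in $C$. We refer to \cite[Chapters 1 and 2]{FF} for the basic properties of $\bA$, $\bB$ and $\bR$ that we recall.

\subsection{Three measures of size}

The tilt $C^\flat=\varprojlim_{x\mapsto x^p}C$ has a multiplicative surjection $a\mapsto a^\sharp$ onto $C$ and a valuation $v(a)=v(a^\sharp)$. Fix $\varpi\in\Cp^\flat$ with $\varpi^\sharp=\pi$. The local ring $\bA=W(\cO_{C^\flat})\otimes_{W(\mathbb F_q)}\cO_K$ consists of the series $\sum_{i\ge0}[a_i]\pi^i$. It has an $\cO_K$-linear automorphism $\varphi$ with $\varphi[a]=[a^q]$. There is a surjection $\theta:\bA\to\cO_C$ with $\theta[a]=a^\sharp$. Its kernel is generated by $\xi=\pi-[\varpi]$, and $\bA$ is $\xi$-adically complete.

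The $\xi$-adic completion $\bR=B_{\rm dR}^+$ of $\bA[1/\pi]$ is a discrete valuation ring with residue map $\theta:\bR\to C$. It contains $\Kbar$ and all $[a]$ with $a\in C^\flat$, and $\bA\cap\xi^N\bR=\xi^N\bA$. The first measure of size is
\[
w_N(y)=\sup\{k\in\ZZ;\ y\in\pi^k\bA+\xi^N\bR\}.
\]
It makes $\bR/\xi^N$ a $K$-Banach algebra. We have
\begin{equation}\label{eq:w}
w_N([a])\ge v(a)-N,\qquad w_N(\xi^iy)\le v(\theta y)\quad(0\le i<N).
\end{equation}
The first inequality follows by expanding $[\varpi]^k=\pi^k(1-\xi/\pi)^k$, and the second from $\bA\cap\xi^i\bR=\xi^i\bA$.

For $m\ge1$ let $\Lambda_m\subset\bR$ be the image of $\bA[[S]]$ under $S\mapsto\xi/\pi^m$. Every $y\in\bR$ has an expansion $y=\sum_{i\ge0}[a_i]\xi^i$ with $a_i\in C^\flat$. The second measure is
\[
\mu_m(y)=\inf_i\,(v(a_i)+mi).
\]

\begin{lemma}\label{lem:mu}
We have $\Lambda_m/\pi^m=(\cO_C/\pi^m)[[S]]$. The number $\mu_m(y)$ does not depend on the expansion. It defines a complete valuation on $\Lambda_m[1/\pi]$ with unit ball $\Lambda_m$. If $y\in\Kbar\cap\Lambda_m[1/\pi]$, then $\mu_m(y)=v(y)$.
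\end{lemma}
\begin{proof}
A series in the kernel of $\bA[[S]]\to\Lambda_m$ has constant term in $\xi\bA$. We may subtract a multiple of $\xi-\pi^mS$, divide by $S$, and repeat. So the kernel is $(\xi-\pi^mS)$. This gives the first claim, and also $\Lambda_m/S=\cO_C$.

The element $[\varpi]/\pi=1-\pi^{m-1}S$ is a unit of $\Lambda_m$. By induction on $i$, we see that $y\in[a]\Lambda_m$ if and only if $v(a_i)+mi\ge v(a)$ for all $i$. So $\mu_m$ is a well-defined norm, and $\Lambda_m$ is complete because it is a separated quotient of $\bA[[S]]$. To check that $\mu_m(y_1y_2)=\mu_m(y_1)+\mu_m(y_2)$ we scale by Teichm\"uller elements until $0\le\mu_m(y_j)<1/2$. Then we reduce modulo $\pi$ and use that the Gauss norm on $\cO_C[[S]]$ is multiplicative. The last claim holds because $v$ extends uniquely to $K(y)$.
\end{proof}

Finally, for $\rho>0$ there is a valuation $v_\rho(\sum[a_i]\pi^i)=\inf(i+\rho v(a_i))$ on $\bA[1/\pi]$. It is non-decreasing in $\rho$, and $v_\rho(\varphi y)=v_{q\rho}(y)$. Let $\bB$ be the completion for all $v_\rho$, denoted $B^+$ in \cite{FF}. It embeds in $\bR$. Arguing term by term with \eqref{eq:w} we find
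\begin{equation}\label{eq:compare}
\mu_m\ge v_1,\qquad w_N\ge\mu_m-(m+1)N,\qquad w_N\ge v_\rho-\rho N\quad(\rho\le1).
\end{equation}

\subsection{Frobenius equations}

Solutions of a linear Frobenius equation are controlled by a jet of fixed order. To allow for bad reduction we include the element
\[
\su=\log([\varpi]/\pi)=-\sum_{j\ge1}\frac{\xi^j}{j\pi^j}\in\Lambda_2[1/\pi].
\]

\begin{lemma}\label{lem:jet}
Let $\Phi\in K[T]$ with $\Phi(0)\ne0$. There is $N\ge 1$ such that the following hold for $h\in\bB$, with all constants independent of $C$.
\begin{enumerate}
\item[(i)] If $\Phi(\varphi)h=0$, then $v_1(h)\ge w_N(h)$. So for fixed $m$ the functions $v_1$, $w_N$ and $\mu_m$ differ by bounded amounts on $\ker\Phi(\varphi)$.
\item[(ii)] If $\Phi(\varphi)h\in\bA$, $\lambda\in K$ and $w_N(h+\lambda\su)\ge0$, then $v(\lambda)\ge0$ and each $v_\rho(h)$ is bounded below in terms of $\Phi$ and $\rho$.
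\end{enumerate}
\end{lemma}
\begin{proof}
Suppose $\Phi(\varphi)h\in\bA$. Solving for $\Phi(0)h$ gives a constant $\kappa\ge0$ with
\begin{equation}\label{eq:doubling}
v_{\rho/q}(h)\ge\min\{v_\rho(h),0\}-\kappa\qquad\text{for all }\rho>0.
\end{equation}

Next let $y\in\bA[1/\pi]$ satisfy $w_N(y)>v_1(y)$. Write $y=\pi^ka+\xi^Ny_1$ with $a\in\bA$, $y_1\in\bA[1/\pi]$ and $k>v_1(y)$. For $\rho\le1$ we get $v_\rho(y)=N\rho+v_\rho(y_1)$, and hence $v_1(y)-v_{1/q}(y)\ge N/2$. By continuity this implication holds on $\bB$. Fix $N_0>2\kappa$. Comparing with \eqref{eq:doubling} we obtain
\begin{equation}\label{eq:jet}
v_1(h)\ge\min\{w_{N_0}(h),0\}.
\end{equation}
Scaling $h$ by powers of $\pi$ and using \eqref{eq:compare} gives (i) for any $N\ge N_0$.

For (ii) take $N=k+1\ge N_0$ with $k$ a power of $p$. The term $j=k$ dominates in $\su$ modulo $\xi^N$, so $w_N(\su)\le-k$. Put $\beta=\min\{v(\lambda),0\}$. The hypothesis gives $w_{N_0}(h)\ge\beta-\kappa_1$ with $\kappa_1\ge0$ independent of $k$. By \eqref{eq:jet}, \eqref{eq:doubling} and \eqref{eq:compare},
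\[
w_N(h)\ge\beta-\kappa_1-\kappa-N/2>\beta-k
\]
once $k$ is large. If $v(\lambda)<0$, then $w_N(h+\lambda\su)=w_N(\lambda\su)<0$, contrary to the hypothesis. So $\beta=0$, and \eqref{eq:jet} and \eqref{eq:doubling} bound all $v_\rho(h)$.
\end{proof}

\subsection{Conjugates}

An \emph{embedding} of $C$ will mean an isometric $\Cp$-embedding into a complete algebraically closed extension $C'$ of $C$.

\begin{lemma}\label{lem:move}
Let $y\in\bR^k$ with $\theta(y)\notin\Cp^k$, and let $M,N\ge1$. There are embeddings $\tau_0,\tau_1,\ldots:C\to C'$ such that $w_N(\tau_iy-y)\ge M$ for all $i$, while $w_N(\tau_iy-\tau_jy)$ is bounded above for $i\ne j$.
\end{lemma}
\begin{proof}
Write $y\equiv\sum_{i<N}[a_i]\xi^i$ modulo $\xi^N$. List the coordinates of $a_0^\sharp$, then those of $a_1^\sharp$, and so on. Let $z$ be the last entry that is not in the completed algebraic closure $C_0$ of the field generated over $\Cp$ by the earlier entries. Say $z$ is a coordinate of $a_\iota^\sharp$. Let $C_1$ be the completed algebraic closure of $C_0(z)$. All $a_i$ are defined over $C_1^\flat$, and those with $i<\iota$ are defined over $C_0^\flat$.

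For small $\Delta\in\Cp$, the substitution $z\mapsto z+\Delta$ changes every $z-a$ with $a\in C_0$, and so every element of $C_0(z)$, by a relative amount at most $|\Delta|/\dist(z,C_0)$. It is therefore an isometric automorphism of the completion of $C_0(z)$. By continuity of roots it extends to an isometric automorphism $\tau_\Delta$ of $C_1$ that moves a prescribed finite set as little as we wish, provided $\Delta$ is small.

We prescribe a high $p$-power root of each entry, namely the one given by $a_i$. Then $\tau_\Delta a_i$ is close to $a_i$. The Teichm\"uller map is continuous for $w_N$, so $w_N(\tau_\Delta y-y)\ge M$.

One coordinate of $\tau_\Delta y-\tau_{\Delta'}y$ has the form $\xi^\iota y_1$ with $\theta(y_1)=\Delta-\Delta'$. So $w_N(\tau_\Delta y-\tau_{\Delta'}y)\le v(\Delta-\Delta')$ by \eqref{eq:w}. Let $\Delta$ run over the numbers $\pi^n\zeta$, with $n$ fixed and large and $\zeta$ a root of unity of order prime to $p$. By amalgamation of valued fields, these $\tau_\Delta$ extend to embeddings of $C$ into a common $C'$.
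\end{proof}

\subsection{Limits}\label{sec:limits}

Fix a non-principal ultrafilter on $\mathbb N$. Limits and the words ``almost all'' refer to it. From now on $C$ is the ring of bounded sequences in $\Cp$ modulo those with $\lim|a_n|=0$. This is a complete algebraically closed extension of $\Cp$. Any sequence in $X(\Cp)$ has a limit in $X(C)$. A bounded sequence in $K$ has its limit in $K$.

By functoriality, sequences in $\bA(\Cp)$ have limits in $\bA(C)$. This map is a homomorphism commuting with $\varphi$ and $\theta$, and $v_\rho(\lim y_n)\ge\lim v_\rho(y_n)$.

Call a sequence $(h_n)$ in $\bB(\Cp)$ \emph{bounded in $\bB$} if $v_\rho(h_n)$ is bounded below for each $\rho$. Since $i+\rho v(a)=2(i+\rho v(a)/2)-i$, such a sequence can be approximated for $v_\rho$, uniformly in $n$, by sequences in $\pi^{-k}\bA$ with $k$ independent of $n$. So it has a limit in $\bB(C)$, and this limit commutes with $\varphi$.

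A \emph{scale} is a sequence of integers $m_n\ge0$ that is either zero or tends to infinity. A sequence $(y_n)$ in $\bR(\Cp)$ is \emph{bounded at this scale} if there is an integer $c\ge1$ with $y_n\in\pi^{-c}\Lambda_{m_n+c}$ for almost all $n$. Such sequences form a ring, on which we define a limit homomorphism.
\begin{itemize}
\item At scale zero we take limits of coefficients in $\bA[[S]]$. The result lies in $\pi^{-c}\Lambda_c(C)\subset\bR(C)$. This is compatible with limits in $\bB$, by \eqref{eq:compare}.
\item If $m_n\to\infty$ we reduce $\pi^cy_n$ modulo $\pi^{m_n}$ using Lemma \ref{lem:mu}, and then take limits of coefficients. The result lies in $C[[s]]$, where $s=\lim\xi/\pi^{m_n}$. A sequence that is already bounded at scale zero has the constant limit $\lim\theta(y_n)$.
\end{itemize}
In both cases the limit vanishes if $\mu_{m_n+c}(y_n)\to\infty$.

If $y\in\pi^{-c}\Lambda_m$ and $|\theta y|\le1$, then $y\in\Lambda_{m+c}$ by the definition of $\mu_m$. If moreover $|\theta y|=1$, then $y$ is a unit there. So a bounded sequence with $\lim\theta(y_n)\ne0$ has a bounded inverse. Also, bounded sequences with $|\theta y_n|\le1$ may be substituted into restricted power series over $K$, and this commutes with limits.

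Thus we can speak of a bounded sequence of $\bR$-points of a rigid space over $K$: its images under $\theta$ lie in one affinoid, and its coordinates there are bounded. Passing to a finite cover by rational subdomains, we see that morphisms over $K$ preserve boundedness and commute with limits.

\section{Limits of approximate intersections}

All our theorems rest on the next statement.

\begin{proposition}\label{prop:main}
Let $P_n\in X(\Cp)$ and $b_n\in K^r$, and let $\ell_n:K^g\to K^r$ be a bounded sequence of linear maps with limit $\ell$. Suppose that $\epsilon_n=\ell_n\log P_n-b_n$ tends to $0$. Let $V$ be the smallest subvariety over $\Kbar$ containing $P=\lim P_n\in X(C)$. If $V$ is non-degenerate for $\ell$, then $V$ is a point.
\end{proposition}

The proof occupies this section. We assume $d=\dim V\ge1$ and seek a contradiction. We enlarge $K$ so that $V$ is defined over $K$ and $X$ has split semistable reduction.

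\subsection{Preparations}

We fix local parameters along the zero section of the N\'eron model, and identify points of the formal group with their parameters.

The point $P$ is generic on $V$, hence smooth. Tangent vectors at $P$ correspond to derivations of $\overline{K(P)}$. So Lemma \ref{lem:nondeg}(i) with $\delta=0$ shows that $\ell$ is injective on $T_P(V)$. We write a prime for the projection to the first $d$ coordinates, and order the coordinates so that $\ell'$ is bijective on $T_P(V)$.

Now apply the implicit function theorem to the system
\begin{equation}\label{eq:system}
x-z\in V,\qquad \tilde\ell'\log z=y.
\end{equation}
We obtain an affinoid $U\subset X^{\rm an}$ over $K$, containing $P$ and almost all $P_n$, with the following property. For $x\in U$, $\tilde\ell$ near $\ell$, and small $y$, there is a unique small solution $z=\Sigma(x,\tilde\ell,y)$, and $\Sigma$ is analytic over $K$. We have $\Sigma(x,\tilde\ell,0)=0$ for $x\in V$. As the system is \'etale, uniqueness also holds for $\bR$-points whose images under $\theta$ satisfy these conditions.

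By density we may assume $P_n\in X(\Kbar)$. Replacing $P_n$ by $P_n-\Sigma(P_n,\ell_n,\epsilon_n')$ does not change $P$. So we may assume
\[
P_n\in V(\Kbar),\qquad\epsilon_n\in\Kbar^r,\qquad\epsilon_n'=0,\qquad\lim\epsilon_n=0.
\]

We note that $P\notin X(\Cp)$. Otherwise $\ell\log P=\lim b_n\in K^r$. Uniqueness in \eqref{eq:system} then shows that an open subgroup of ${\rm Gal}(\Kbar/K)$ fixes $P$. By the Ax-Sen-Tate Theorem \cite{Ax70} we would have $P\in X(\Kbar)$, that is, $d=0$.

\subsection{Lifting the points}

We use Raynaud's uniformisation \cite{BL}. There is an extension $\cG$ of an abelian scheme $\mathcal A$ by a split torus $\mathbb T$ over $\cO_K$, and a surjective analytic homomorphism $\pr:\cG_K^{\rm an}\to X^{\rm an}$ whose kernel is a lattice. It identifies the formal completion of $\cG$ along its special fibre with that of the identity component of the N\'eron model. In particular $\pr$ is injective on integral points. We write $\cG$ multiplicatively.

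Let $F_1\in\ZZ[T]$ be the characteristic polynomial of Frobenius on the special fibre of $\mathcal A$. By Weil's theorem its complex roots have absolute value $q^{1/2}$. Put $F=(T-q)F_1$. Then $F(\varphi)$ kills $\cG(\bA/\pi)$. So
\[
\psi(\gamma)=\log(F(\varphi)\gamma)
\]
defines a homomorphism $\cG(\bA)\to\pi^{-c_0}\bA^g$ for some constant $c_0$. It commutes with limits and kills the Teichm\"uller points of $\mathbb T(\bA)$.

If $\gamma\in\cG(\bA)$ and $\theta(\gamma)$ is in the formal group, then the parameters of $\gamma$ have positive valuation for every $v_\rho$. Hence $\log\gamma\in\bB^g$ and $F(\varphi)\log\gamma=\psi(\gamma)$. Likewise $\log x\in\bR^g$ converges for every $x\in X(\bR)$ with $\theta(x)$ in the formal group. Over $\Cp$ every point has a multiple of this kind, so there both logarithms extend to all points.

Lift $P_n$ to a fixed bounded fundamental region in $\cG(\Cp)$. Since $\cG$ is smooth, we find
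\[
x_n=\pr(\gamma_n[\alpha_n])\in X(\bR(\Cp))\quad\text{with}\quad\theta(x_n)=P_n.
\]
Here $\gamma_n\in\cG(\bA(\Cp))$, and the coordinates of $\alpha_n\in\mathbb T(\Cp^\flat)$ are powers of $\varpi$ with bounded rational exponents. The sequence $(x_n)$ is bounded at scale zero. Writing $[\varpi]=\pi\exp\su$ shows that $\log\pr[\alpha_n]\in K^g+K^g\su$. Therefore
\begin{equation}\label{eq:yn}
y_n:=\ell_n\log x_n-b_n=h_n+\lambda_n\su,\qquad F(\varphi)h_n-\ell_n\psi(\gamma_n)\in K^r,
\end{equation}
with $h_n\in\bB^r$ and $\lambda_n\in K^r$. For $\Phi=\pi^{c_1}(T-1)F$ with $c_1$ large we have $\Phi(\varphi)h_n\in\bA^r$. Let $N$ be given by Lemma \ref{lem:jet} for this $\Phi$, and put
\[
k_n=\max\{0,-w_N(y_n)\}.
\]

The point $P_n$ is itself a point of $V(\bR)$, because $\Kbar\subset\bR$.

\begin{lemma}\label{lem:lift}
If $(y_n)$ is bounded at some scale, then so is the sequence $(P_n)$ in $V(\bR)$. Its limit $\hat P$ lifts $P$ and satisfies $\ell\log(\lim x_n-\hat P)=\lim y_n$.
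\end{lemma}
\begin{proof}
Put $z_n=x_n-P_n$. Then $\theta(z_n)=0$ and $\ell_n\log z_n=y_n-\epsilon_n$. Since $\epsilon_n'=0$ we have $z_n=\Sigma(x_n,\ell_n,y_n')$. So $(z_n)$, $(P_n)$ and $(\epsilon_n)$ are bounded at the given scale $(m_n)$. As $\epsilon_n$ is algebraic over $K$, Lemma \ref{lem:mu} yields $\mu_{m_n+c}(\epsilon_n)=v(\epsilon_n)\to\infty$ for a suitable $c$. Thus $\epsilon_n$ disappears in the limit.
\end{proof}

\subsection{The unbounded case}

Suppose $k_n\to\infty$. Expand $y_n=\sum_i[a_{n,i}]\xi^i$. Lemma \ref{lem:jet}(ii), applied to $\pi^{k_n}y_n$, bounds $\mu_2(\pi^{k_n}y_n)$ from below. So there is a constant $c$ with
\[
v(a_{n,i})\ge-k_n-c-2i\qquad\text{for all }i.
\]
We have $v(a_{n,0})=v(\epsilon_n)\to\infty$. By \eqref{eq:w} there is an index $1\le i<N$ with $v(a_{n,i})\le N-k_n$.

Let $m_n$ be the least integer such that $v(a_{n,i})+im_n\ge0$ for all $i\ge1$. Then $Nm_n\ge k_n-N$. So $(m_n)$ is a scale, and $(y_n)$ is bounded at it. For $i>N$,
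\[
v(a_{n,i})+i(m_n-1)\ge(i-N)(m_n-3)-4N-c,
\]
which tends to infinity uniformly in $i$. Hence $y(s)=\lim y_n$ is a tuple of polynomials of degree at most $N$, and $y(0)=0$. The same estimate shows that the minimality of $m_n$ is due to an index $i\le N$. For this index $v(a_{n,i})+im_n<N$. So $y(s)$ is not constant.

Lemma \ref{lem:lift} provides $\hat P\in V(C[[s]])$ with $\ell\log(P-\hat P)=y(s)$. It specialises to $P$, so it is generic over $K$. This contradicts Lemma \ref{lem:nondeg}(i) for $\UU=C((s))$, $D=d/ds$ and $\delta=-y(s)$.

\subsection{The bounded case}

We may now assume that $(k_n)$ is bounded. By Lemma \ref{lem:jet}(ii), $(\lambda_n)$ is bounded and $(h_n)$ is bounded in $\bB$. We take limits at scale zero and drop the index $n$ to denote them. By Lemma \ref{lem:lift} and \eqref{eq:yn} there is a lift $\hat P\in V(\bR(C))$ of $P$ with
\begin{equation}\label{eq:limit}
\ell\log(\pr(\gamma[\alpha])-\hat P)=h+\lambda\su,\qquad F(\varphi)h-\ell\psi(\gamma)\in K^r.
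\end{equation}
Over any extension $C'$ of $C$, let $\bE$ denote the kernel of $F(\varphi)$ on $\bB$.

\begin{lemma}\label{lem:conj}
Let $\tau,\tilde\tau:C\to C'$ be embeddings such that $\tau P-\tilde\tau P$ is in the formal group. Then $\ell\log(\tau\hat P-\tilde\tau\hat P)\in\bE^r$.
\end{lemma}
\begin{proof}
The embeddings are isometric, so $\omega=(\tau\gamma/\tilde\tau\gamma)[\tau\alpha/\tilde\tau\alpha]$ lies in $\cG(\bA(C'))$. As $\pr$ is injective on integral points, $\theta(\omega)$ is in the formal group. Thus $\log\omega\in\bB^g$ and $F(\varphi)\log\omega=\tau\psi(\gamma)-\tilde\tau\psi(\gamma)$. Both embeddings fix $\su$. So the first part of \eqref{eq:limit} gives
\[
\ell\log(\tau\hat P-\tilde\tau\hat P)=\ell\log\omega-(\tau h-\tilde\tau h),
\]
and the second part shows that $F(\varphi)$ kills this element.
\end{proof}

Embed $U$ in a unit polydisc, and fix $m$ such that the coordinates of $\hat P$ lie in $\Lambda_m$. For each large integer $M$ we apply Lemma \ref{lem:move} to these coordinates, which is possible since $P\notin X(\Cp)$. We obtain embeddings $\tau_i:C\to C_M$. Put
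\[
z_{ij}=\tau_i\hat P-\tau_j\hat P,\qquad\delta_{ij}=\ell\log z_{ij}\in\bE^r.
\]
Implied constants below are independent of $M$, $i$ and $j$.

As $M\to\infty$ we have $w_N(\delta_{ij})\to\infty$ uniformly in $i,j$. By Lemma \ref{lem:jet}(i) the same holds for $v_1(\delta_{ij})$. Since $z_{ij}=\Sigma(\tau_i\hat P,\ell,\delta_{ij}')$,
\begin{equation}\label{eq:small}
\mu_m(z_{ij})\ge v_1(\delta_{ij})-O(1).
\end{equation}
So for fixed $M$ the last assertion of Lemma \ref{lem:move} bounds $v_1(\delta_{ij})$ from above for $i\ne j$.

Write $\bE_t=\{y\in\bE;\ v_1(y)\ge t\}$. Let $t=t_M$ be the largest integer such that infinitely many $\delta_{i0}$ are congruent to one another modulo $\bE_t^r$. It exists, and $t_M\to\infty$. We discard the other indices and renumber. Then all $\delta_j=\delta_{j0}$ lie in $\bE_t^r$, and they occupy infinitely many classes modulo $\bE_{t+1}^r$.

If $W\subset\bE$ is a finite-dimensional $K$-subspace, then $W\cap\bE_t$ is compact and has finite image in $\bE_t/\bE_{t+1}$. So we can order the indices $j\ge1$ such that, for $1\le j\le d+1$,
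\begin{equation}\label{eq:indep}
\text{some coordinate of $\delta_j$ is not in }W_j+\bE_{t+1},
\end{equation}
where $W_j$ is the $K$-span of the coordinates of $\delta_1,\dots,\delta_{j-1}$.

\medskip

Next we build a valued field from these data. On the ultraproduct over $M$ of the fraction fields of the rings $\Lambda_m(C_M)$, put
\[
\nu(y)=\lim_M\mu_m(y_M)/t_M\in[-\infty,\infty].
\]
Then $\{\nu>-\infty\}/\{\nu=\infty\}$ is a field with a real valuation $\nu$. This valuation is trivial on $K$, so it has residue characteristic $0$. Let $\UU$ be an algebraically closed, spherically complete extension.

For $0\le j\le d+1$ the points $\tau_j\hat P$ define $Q_j\in V(\UU)$. Each $Q_j$ is generic over $K$, because for $f\in K(V)^\times$ the number $\mu_m(f(\tau_j\hat P))=\mu_m(f(\hat P))$ is finite and independent of $M$. We keep the notation $\delta_j$ for the resulting elements of $\UU^r$. By \eqref{eq:small} the parameters $z_{j0}$ of $Q_j-Q_0$ satisfy $\nu(z_{j0})\ge1$. The value at $z_{j0}$ of a convergent power series over $K$ differs from its truncation below degree $k$ by an element with $\nu\ge k$. In particular $\delta_j=\ell\log z_{j0}$ holds as a convergent series in $\UU$.

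The derivation comes from the weights of Frobenius. We have
\[
\bE=\ker F_1(\varphi)\oplus\ker(\varphi-q),
\]
and we give these summands the weights $1$ and $2$. Let $\beta$ be the tuple of the components of all coordinates of $\delta_1,\dots,\delta_{d+1}$. Let $f=\sum f_k$ be a polynomial over $K$, with $f_k$ homogeneous of weight $k$.

As $\varphi$ is a ring homomorphism, $f_k(\beta)$ is killed by $\Phi_k(\varphi)$ for some $\Phi_k\in\QQ[T]$, independent of $M$, whose complex roots all have absolute value $q^{k/2}$. The $\Phi_k$ are pairwise coprime. So $f_k(\beta)$ is obtained from $f(\beta)$ by applying a fixed polynomial in $\varphi$. Since $\varphi$ does not decrease $v_1$,
\[
v_1(f_k(\beta))\ge v_1(f(\beta))-O_f(1).
\]
By Lemma \ref{lem:jet}(i) for $\prod\Phi_k$ we may replace $v_1$ by $\mu_m$ here. Dividing by $t_M$ we find $\nu(f(\beta))=\min_k\nu(f_k(\beta))$ in $\UU$. Consequently
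\[
D(f(\beta))=\sum_kk\,f_k(\beta)
\]
is a well-defined $K$-derivation of $K[\beta]\subset\UU$ with $\nu(Dy)\ge\nu(y)$. It extends with this property to $K(\beta)$ and then, by Lemma \ref{lem:extend}, to $\UU$.

As $D$ is continuous we may differentiate series term by term. This gives $D\delta_j=\ell(\partial Q_j-\partial Q_0)$. Each entry $y$ of $\beta$ satisfies $Dy=y$ or $Dy=2y$. So $\beta$ has transcendence degree at most $1$ over the constants, and $D$ is injective on the $K$-span of its entries. By \eqref{eq:indep} and Lemma \ref{lem:jet}(i), some coordinate of $\delta_j$ remains outside the $K$-span of the coordinates of $\delta_1,\dots,\delta_{j-1}$ in $\UU$. The same is therefore true for the $D\delta_j$.

Lemma \ref{lem:nondeg}(ii) now yields $d+1\le d$. This contradiction completes the proof of Proposition \ref{prop:main}.\qed

\section{Proximity to subgroups}

\subsection{Uniform lower bounds}

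Here is the refinement of Theorem \ref{thm:higher} mentioned in the introduction.

\begin{theorem}\label{thm:general}
Let $V\subset X$ be a subvariety over $K$, let $\Omega$ be a finite union of affinoid subdomains of $V$, and let $\mathcal L$ be a compact set of linear maps $K^g\to K^r$. Suppose that $\dim Z<\dim\ell(Y)$ whenever $\ell\in\mathcal L$ and $Z\subset V$ is a subvariety of positive dimension that meets $\Omega$ and lies in a translate of the abelian subvariety $Y$. Then there are a finite extension $L/K$ and constants $c>0$ and $N\ge1$ with
\[
|\ell\log P-b|\ge c\,\dist(P,X(L))^N
\]
for all $P\in\Omega(\Cp)$, $\ell\in\mathcal L$ and $b\in K^r$.
\end{theorem}
\begin{proof}
Let $K_n$ be the compositum of the finitely many extensions of $K$ of degree at most $n$. If the theorem fails, there are $P_n$, $\ell_n$ and $b_n$ such that $\epsilon_n=\ell_n\log P_n-b_n$ satisfies
\begin{equation}\label{eq:fail}
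|\epsilon_n|<n^{-1}\dist(P_n,X(K_n))^n.
\end{equation}
Let $P\in\Omega(C)$ and $\ell\in\mathcal L$ be the limits, and let $V_1\subset V$ be the smallest subvariety over $\Kbar$ containing $P$. It meets $\Omega$. If it were degenerate for $\ell$, with witness $Y$, then a fibre component of $V_1\to X/Y$ through a point of $\Omega$ would violate the hypothesis. So $P\in X(\Kbar)$ by Proposition \ref{prop:main}. Thus $\dist(P_n,P)\to0$ and $b_n\to\ell\log P$.

The point $P$ is isolated in its fibre of $\ell\log$ on $V$. Otherwise the fibre contains a non-constant formal curve through $P$, and its Zariski closure violates the hypothesis by Lemma \ref{lem:ax} with $\delta=0$. By Weierstrass preparation, $(x,\tilde\ell)\mapsto(\tilde\ell\log x,\tilde\ell)$, with $x\in V$, is therefore a finite map of analytic germs over $K(P)$ at $(P,\ell)$. So each parameter of $x-P$ is a root of a monic polynomial, of degree $e$ say, whose coefficients are analytic in $(\tilde\ell\log x,\tilde\ell)$.

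Evaluate these coefficients at $(b_n,\ell_n)$. We get a monic polynomial over $K(P)$ whose value at the corresponding parameter of $P_n-P$ is $O(|\epsilon_n|)$. It has a root within $O(|\epsilon_n|^{1/e})$ of that parameter. This root lies in $K_{n_0}$, where $n_0=e[K(P):K]$. Hence $\dist(P_n,X(K_{n_0}))^e=O(|\epsilon_n|)$ for almost all $n$, which contradicts \eqref{eq:fail}.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:curve} and \ref{thm:higher}]
Put $r=1+\dim V$ and let $\mathcal L$ be the compact set of $\ell$ with $\ell(\cO_K^g)=\cO_K^r$. Every analytic coset of codimension $r$ is defined by such a map. We have $\dim\ell(Y)\ge r+\dim Y-g$. So the hypothesis of Theorem \ref{thm:general} holds for $\Omega\subset\oa V$. Finally, $|\log P-\log Q|=O(\dist(P,Q))$ when this distance is small. This proves Theorem \ref{thm:higher}. In Theorem \ref{thm:curve} we have $\oa V=V$.
\end{proof}

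\subsection{A single analytic coset}

\begin{proof}[Proof of Theorem \ref{thm:single}]
Let $H$ be given by $\ell\log P=b$. Suppose that points $P_n$ approach both $V$ and $H$, while none is within $\eta$ of $V\cap H$. We replace $V$ by the smallest subvariety over $\Kbar$ containing $P=\lim P_n$, and enlarge $K$. As $P$ is a smooth point, Hensel's Lemma lets us move the $P_n$ onto $V$ without changing $P$. After translating by a point of $V(K)$ and shrinking $X$, we may assume that $V$ lies in no proper coset. Since $b=\lim\ell\log P_n$ lies in the image of $\ell$, we may still take $\ell$ to be surjective onto $K^r$.

Choose $Y_0$ maximising $e_V(Y)-\dim\ell(Y)$, and of largest dimension with this property. Then the image of $V$ in $X/Y_0$ is non-degenerate for the induced map to $K^r/\ell(Y_0)$. By Proposition \ref{prop:main} this image is a point, so $Y_0=X$. Thus
\begin{equation}\label{eq:typical}
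e_V(Y)-\dim\ell(Y)\le\dim V-r\qquad\text{for all }Y.
\end{equation}

Let $k$ be the dimension of the kernel of $\ell$ on $T_P(V)$. As $P$ is generic, this dimension is constant near $P$. So the formal fibre of $x\mapsto\ell\log(x-P)$ at $P$ is smooth, parametrised by some $Q\in V(C[[s_1,\dots,s_k]])$. Apply Theorem \ref{thm:ax} to $Q$ and $y=\log(Q-P)$. Since $\ell(y)=0$ we obtain
\[
\dim Y+k\le\dim Y-\dim\ell(Y)+e_V(Y).
\]
By \eqref{eq:typical} we have $k\le\dim V-r$, so $\ell$ is surjective on $T_P(V)$. The implicit function theorem, applied as in \eqref{eq:system} after adding coordinates to $\ell$, gives points of $V\cap H$ with limit $P$. Their distance to $P_n$ tends to $0$, a contradiction.
\end{proof}

\subsection{Number fields}\label{sec:nf}

Now let $X$ be defined over a number field $k$ with completion $K$. Let $\hat h$ be the N\'eron-Tate height of an ample symmetric line bundle. We write $\langle P\rangle$ for the smallest torsion coset containing $P$. The conjugates of $P$ are its images under the $k$-embeddings $k(P)\to\Cp$. The next lemma plays the part of the complexity bound in \cite[Section 9.1]{HP}.

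\begin{lemma}\label{lem:lattice}
Let $L/K$ be finite, $h_0\ge0$ and $\vartheta>0$. There is $\eta>0$ such that only finitely many $\langle P\rangle$ arise from points $P\in X(\overline k)$ with $\hat h(P)\le h_0$ that have a proportion at least $\vartheta$ of their conjugates within $\eta$ of $X(L)$.
\end{lemma}
\begin{proof}
We may assume that all endomorphisms are defined over $L$. Let $X_1\subset X(\Cp)$ be a ball around $0$ in the formal group of the N\'eron model over $\cO_L$. It is a subgroup, stable under $\End(X)$. We take it so small that, by Liouville's inequality, any non-zero algebraic point with a proportion $\vartheta$ of its conjugates in $X_1$ has height at least $1$. Choose $M\ge1$ with $MX(L)\subset X_1$. Choose $\eta$ such that $X(L)+X_1$ contains the $\eta$-neighbourhood of $X(L)$.

For $P$ as in the statement put $I=\{\alpha\in\End(X);\ \alpha(MP)=0\}$. The function $\alpha\mapsto\hat h(\alpha(MP))$ is a positive semi-definite quadratic form on $\End(X)$. It vanishes on $I$ and is at least $1$ off $I$. For a fixed Euclidean norm it is $O(\|\alpha\|^2)$, uniformly in $P$.

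So the projection of $\End(X)$ orthogonal to $I$ is a lattice whose minimum is bounded below. By Minkowski's Theorem its covolume is bounded below, and therefore the covolume of $I$ is bounded above. This leaves finitely many possibilities for $I$.

If $\langle P\rangle$ is a translate of $Y$, choose $\alpha\in\End(X)$ whose kernel has identity component $Y$. Then $\alpha(P)$ is torsion, so $\alpha\in I$. Thus $\langle P\rangle$ is one of the finitely many components of $\bigcap_{\alpha\in I}\ker(M\alpha)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:global}]
By Habegger's theorem \cite{Hab} the height is bounded on $\oa V(\overline k)\cap X^{[\dim V]}$. Apply Liouville's inequality to equations of $V\smallsetminus\oa V$. We obtain a finite union of affinoids $\Omega\subset\oa V$ that omits a proportion at most $\vartheta/2$ of the conjugates of each such point.

Take $L$, $c$ and $N$ from Theorem \ref{thm:higher}, take $\eta$ from Lemma \ref{lem:lattice} for $\vartheta/2$, and put $\epsilon=c\eta^N$. The points in question then give only finitely many $\langle P\rangle$. Each $P$ is isolated in $V\cap\langle P\rangle$, as a component of positive dimension would be anomalous. So there are only finitely many $P$.
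\end{proof}

To conclude we recover the theorem of Habegger and Pila. Let $V$ be a curve over $k$ that lies in no proper algebraic subgroup. After enlarging $k$ we may write the smallest coset containing $V$ as $P_0+Y$, with $P_0\in V(k)$, and assume that all abelian subvarieties are defined over $k$.

Suppose $P\in V\cap H$, where $H$ is an algebraic subgroup of codimension at least $2$. Then $H+Y$ contains $V$, so it equals $X$. Hence $T_0(Y)\to T_0(X/H)$ is surjective and $P-P_0\in Y_K^{[2]}$. By Theorem \ref{thm:higher} for $V-P_0\subset Y$, all conjugates of all such $P$ lie in $X(L)$ for a single $L$. Their height is bounded by R\'emond's theorem \cite[Corollaire 1.6]{RemII}. By Lemma \ref{lem:lattice} they lie in finitely many proper algebraic subgroups, each of which meets $V$ in a finite set.

\end{document}
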